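# Explicit volume and birationality bounds for Fano varieties and varieties of general type in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M=(2/\epsilon)^{2^{(n+3)^2}}$. We prove that every $\epsilon$-lc weak Fano $n$-fold satisfies $(-K_X)^n\ge 1/M$, and that $|-kK_X|$ is birational for all $k\ge M$. The same bounds hold for polarised $\epsilon$-lc Calabi–Yau varieties and, with $\epsilon=1$, for the canonical divisor of every smooth projective variety of general type. This makes the theorem of Hacon–McKernan, Takayama and Tsuji, and Birkar's theorem on anti-pluricanonical maps, explicit in all dimensions.

## 1. Introduction

We work over $\mathbb C$. Chen and Chen [CC1] proved that a terminal weak $\mathbb Q$-Fano threefold has $P_{-6}>0$ and satisfies the optimal bound $-K^3\ge 1/330$. Their underlying question makes sense in every dimension, for both $K$ and $-K$: how small can the volume be, and which multiples give sections and birational maps?

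**Previous results.** In dimension three the answers are explicit.

- For terminal weak Fano threefolds, $|-kK|$ is birational for $k\ge97$ by Chen–Jiang [CJ], and for $k\ge 59$ by Jiang–Zou [JZ].
- For threefolds of general type, $|kK|$ is birational for $k\ge 57$ [CC2, C2]. Bie–Du–Yu [BDY1] recently obtained the optimal volume bound $1/420$.

In higher dimensions, uniform bounds exist by Hacon–McKernan [HM], Takayama [Ta] and Tsuji [Ts] for varieties of general type, and by Birkar [B1, B2] for Fano and polarised varieties. These proofs use Noetherian arguments and do not give numbers. Finding an explicit pluricanonical bound for $n\ge4$ is Problem 1.1 of [C1].

Explicit bounds are known under extra hypotheses, such as $K_X$ being Cartier, nef and big (see [H]), or the existence of enough sections (see [Z]). Lower volume bounds polynomial in $\epsilon$ are known for surfaces [Bie], and polynomial *upper* bounds for anticanonical volumes are known in all dimensions [BDY2]. To my knowledge, no unconditional explicit lower volume bound or birationality bound was known in any dimension $n\ge 4$, either for terminal Fano varieties or for varieties of general type.

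**New results.** For $n\ge1$ and $0<\epsilon\le1$ put
$$M(n,\epsilon)=(2/\epsilon)^{2^{(n+3)^2}}.$$

**Theorem 1.1.** *Let $X$ be a projective $\epsilon$-lc variety of dimension $n$. Let $L$ be a nef and big $\mathbb Q$-Cartier integral Weil divisor such that $L+K_X$ is nef and $L-K_X$ is pseudo-effective. Put $M=M(n,\epsilon)$. Then:*

1. *the Seshadri constant of $L$ at a very general point is at least $M^{-1/n}$, and hence $L^n\ge 1/M$;*
2. *$|kL|$ and $|K_X+kL|$ define birational maps for every integer $k\ge M$.*

**Corollary 1.2.**

1. *If $X$ is an $\epsilon$-lc weak Fano $n$-fold, then $(-K_X)^n\ge 1/M(n,\epsilon)$, and $|-kK_X|$ is birational for $k\ge M(n,\epsilon)$. For terminal or canonical $X$ one may take $\epsilon=1$.*
2. *If $X$ is a smooth projective $n$-fold of general type, then $\operatorname{vol}(K_X)\ge 2^{-2^{(n+3)^2}}$, and $|kK_X|$ is birational for $k\ge 2^{2^{(n+3)^2}}$.*
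3. *If $X$ is projective and $\epsilon$-lc with $K_X\equiv0$, then Theorem 1.1 applies to every nef and big $\mathbb Q$-Cartier integral divisor on $X$.*

For (1) take $L=-K_X$. For (2) take $L=K$ on the canonical model [BCHM].

Two levels of exponentiation are unavoidable. Esser–Totaro–Wang [ETW] construct $n$-folds of general type with volume about $2^{-2^{n/2}}$, as well as terminal Fano $n$-folds with doubly exponentially small volume. I make no claim that the exponent $(n+3)^2$ is optimal. Birkar's non-explicit theorem [B2] does not need the hypothesis that $L+K_X$ is nef, but our proof does.

**Outline.** Suppose that the Seshadri constant of $L$ is very small. The first large gap between the successive minima of $L$ gives a rational fibration, possibly over a point, on whose fibres $L$ is small in all directions (§6).

As in [HMX, B1], birational boundedness then prevents a large multiple $\mu L$ from creating non-klt singularities on these fibres. We make this step quantitative, with polynomial dependence on the degree, using Jung's method of monomialisation (§§3–4). The connectedness lemma then shows that the general fibre avoids the indeterminacy locus (§7).

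On that fibre, the absence of singular divisors bounds the local Cartier indices of $L$. The Hilbert function therefore satisfies a short linear recurrence. This produces an effective integral divisor, which bounds $\mu$ (§5).

## 2. Conventions and quoted results

In a pair $(Y,B)$, the $\mathbb Q$-divisor $B$ **need not be effective**. Its positive part is $B^+$. We write $A_B(v)$ for the log discrepancy of a divisorial valuation $v=c\cdot\operatorname{ord}_E$, which is homogeneous in $c$, and we put $A=A_0$. The pair is $\eta$-lc (respectively klt) if $A_B(\operatorname{ord}_E)\ge\eta$ (respectively $>0$) for every prime divisor $E$ over $Y$. Its non-klt locus is $\operatorname{Nklt}(Y,B)$.

For smooth $Y$ we use two standard facts.

- If $G\ge0$ and $\operatorname{mult}_yG\le\gamma$, then $v(G)\le\gamma A(v)$ whenever the centre of $v$ contains $y$.
- If $B^+$ has simple normal crossing (snc) support and coefficients at most $1-\eta$, where $0<\eta\le1$, then $A_B\ge\eta A$.

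We use Kawamata–Viehweg vanishing, the negativity lemma, and the following results.

**(F1) Connectedness** [KM, Theorem 5.48]. Let $f:Y\to X$ be a resolution and write $K_Y+\Gamma=f^*(K_X+\Theta)$ with $\Theta\ge0$. Then $\operatorname{Nklt}(Y,\Gamma)\cap f^{-1}(p)$ is connected for every $p\in X$.

**(F2) Degrees of boundaries** [HMX, Lemma 3.2]. Let $F$ be smooth and projective of dimension $d$. Let $H$ be a base point free divisor defining a birational morphism, and put $H'=(4d+2)H$. For every reduced divisor $\Sigma$,
$$\Sigma\cdot H'^{\,d-1}\le2^d\operatorname{vol}(K_F+\Sigma+H').$$

**(F3) Subadjunction** (Kawamata; in this generality [FH, Theorem 1.2]). Let $X$ be projective, let $\Theta\ge0$, and let $V$ be an lc centre of $(X,\Theta)$. The pair need only be lc at the generic point of $V$. On every sufficiently high resolution $F'$ of the normalisation $V^\nu$,
$$(K_X+\Theta)|_{F'}\sim_{\mathbb Q}K_{F'}+\Delta'+M',$$
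where $M'$ is nef and the negative part of $\Delta'$ is exceptional over $V^\nu$.

**(F4) Normalised volume.** For a klt point $p$ of a $d$-fold $V$, let $\widehat{\operatorname{vol}}(V,p)=\inf_v A(v)^d\operatorname{vol}(v)$, taken over valuations centred at $p$. It is at most $d^d$ [LX, Theorem 1.6]. Under a finite Galois cover of germs that is étale in codimension one, it is multiplied by the degree [XZ, Theorem 1.3].

**(F5) Differentiation** ([EKL, Proposition 2.3], [La, Proposition 5.2.13]). Let $X^\circ$ and $T$ be smooth varieties, with $T$ affine. Let $\Gamma\subset\mathcal V\subset X^\circ\times T$ be irreducible subvarieties, with $\mathcal V$ dominating $X^\circ$. If $\mathcal L$ is a line bundle on $X^\circ$ and $E\in|\mathrm{pr}_1^*\mathcal L|$, then there is $E'\in|\mathrm{pr}_1^*\mathcal L|$ not containing $\mathcal V$ such that
$$\operatorname{mult}_\Gamma E'\ge\operatorname{mult}_\Gamma E-\operatorname{mult}_{\mathcal V}E.$$

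We also use an inequality of Ambro–Ito, stated as (6.1).

## 3. Monomialisation with bounded exponents

For integers $d\ge0$ and $\delta\ge2$ put $\Lambda_d(\delta)=\delta^{2^{d+2}-4}$. Thus $\Lambda_0=1$ and $\Lambda_d(\delta)=\delta^4\Lambda_{d-1}(\delta^2)$.

Let $\mathbb D^d$ be the closed unit polydisc. A *$\Lambda$-chart* for a polynomial $h$ on $\mathbb C^d$ is a holomorphic map $\pi$ from an open polydisc containing $\mathbb D^d$ to $\mathbb C^d$ such that
$$h\circ\pi=\text{unit}\cdot w^b,\qquad \pi^*(dx_1\wedge\dots\wedge dx_d)=\text{unit}\cdot w^\kappa\,\frac{dw_1}{w_1}\wedge\dots\wedge\frac{dw_d}{w_d},$$
with $0\le b_j\le\Lambda$ and $1\le\kappa_j\le\Lambda$ for all $j$.

**Lemma 3.1.** *Let $h\ne0$ have degree at most $\delta$. Up to a null set, every compact set $K\subset\mathbb C^d$ is covered by the sets $\pi(\mathbb D^d)$ for finitely many $\Lambda_d(\delta)$-charts $\pi$ for $h$.*

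*Proof.* We use Jung's method and induction on $d$. The cases $d=0$ and $h$ constant are trivial. After a linear change of coordinates, $h(x,y)$ is monic in the last variable $y$. The discriminant of its squarefree part is a nonzero polynomial in $x\in\mathbb C^{d-1}$ of degree at most $\delta^2$. By induction, it suffices to cover the part of $K$ lying over $\pi'(\mathbb D^{d-1})$, where $x=\pi'(w)$ is a $\Lambda'$-chart for the discriminant and $\Lambda'=\Lambda_{d-1}(\delta^2)$.

*Step 1: the roots.* The distinct roots $\xi_l$ of $h(\pi'(w),y)$ are locally bounded and unramified away from the coordinate hyperplanes. So they are holomorphic functions of $w_1^{1/\delta!},\dots,w_{d-1}^{1/\delta!}$. Their differences divide the discriminant. Hence each difference is a unit times a monomial with rational exponents in $[0,\Lambda']$.

Fix $i$, and write $\xi_l-\xi_i=\text{unit}\cdot w^{\alpha_l}$ for $l\ne i$. The difference of any two of these functions is again a unit times a monomial. Therefore the vectors $\alpha_l$ are totally ordered componentwise [BM, Lemma 4.7]. Add $0$ and $\infty$ to this chain, with the convention $w^\infty=0$.

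Put $z=(y-\xi_i)/R$, with the constant $R$ so large that $|z|\le1$ at all points under consideration. Almost every such point satisfies, for some $i$ and some consecutive distinct members $\alpha\le\beta$ of the chain,
$$\xi_i\text{ is a root nearest to }y,\qquad |w^\alpha|\ge|z|\ge|w^\beta|. \tag{3.1}$$
We fix $i,\alpha,\beta$ and cover this region.

*Step 2: a small ramified cover.* Consider $\xi_i$ together with at most two further roots realising $\alpha$ and $\beta$. The monodromy around $w_j=0$ has orbits of length at most $\delta$. So a substitution $w_j\mapsto w_j^{e_j}$, with $e_j\le\delta^3$ and $e_j\mid\delta!$, makes these three roots single-valued. Make this substitution and keep the notation.

Now $\alpha$ and, if finite, $\beta$ are integral vectors. Their entries, and the entries of the Jacobian exponent $\kappa$ of $\pi'$, are at most $\Lambda''=\delta^3\Lambda'$.

*Step 3: monomial maps.* In the coordinates $(-\log|w_j|,-\log|z|)$, the inequalities in (3.1), together with $|w_j|\le1$, define a cone. Write $\mathbf e_j$ for the standard basis vectors and $\alpha(j)$ for the entries of $\alpha$. If $\beta$ is finite, the cone is generated by the vectors $(\mathbf e_j,\alpha(j))$ and $(\mathbf e_j,\beta(j))$. If $\beta=\infty$, it is generated by the $(\mathbf e_j,\alpha(j))$ and $(0,1)$.

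By Carathéodory's theorem, the cone is a union of cones spanned by $d$ independent generators. For each of these, take the monomial map $\zeta\mapsto(w,z)$ whose exponent matrix has these generators as its columns. The image of $\mathbb D^d$ contains the corresponding part of the region.

Let $\pi(\zeta)=(\pi'(w),\,\xi_i(w)+Rz)$. This map is holomorphic near $\mathbb D^d$, and
$$\pi^*(dx\wedge dy)=\text{unit}\cdot w^\kappa z\,\bigwedge_j\frac{d\zeta_j}{\zeta_j}.$$
As a monomial in $\zeta$, the function $w^\kappa z$ has exponents between $1$ and $2\Lambda''$.

*Step 4: the polynomial.* If $\alpha_l\le\alpha$, write $y-\xi_l=w^{\alpha_l}g_l$. If $\alpha_l\ge\beta$ or $l=i$, write $y-\xi_l=zg_l$. Since $z/w^\alpha$ and, for finite $\beta$, $w^\beta/z$ are monomials in $\zeta$ with nonnegative exponents, each $g_l$ is holomorphic in the $\zeta_j^{1/\delta!}$.

Let $S$ be the closure of the set of $\zeta\in\mathbb D^d\cap(\mathbb C^*)^d$ at which $\xi_i$ is a nearest root. At such points
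$$|y-\xi_l|\ge\max\{|y-\xi_i|,\ \tfrac12|\xi_l-\xi_i|\}.$$
So all branches of all the $g_l$ are bounded away from zero on $S$, and hence near $S$.

Near $S$, therefore, $h\circ\pi$ is locally a unit times a monomial. It has at most $\delta$ factors $y-\xi_l$, and each contributes exponents no larger than those of $z$. So its exponents are at most $\delta\Lambda''=\Lambda_d(\delta)$. Covering the compact set $S$ by finitely many small polydiscs, and translating and rescaling them, gives the required charts. ∎

**Corollary 3.2.** *Let $(\mathbb P^d,\Delta)$ be $\eta$-lc, with $\eta\in(0,1]$ rational, and suppose that $\deg\operatorname{Supp}\Delta^+\le\delta$. Then $(\mathbb P^d,(1+\theta)\Delta)$ is klt for $\theta=\eta/\Lambda_d(\delta)$.*

*Proof.* On a standard affine chart write $\Delta=-\frac1k\operatorname{div}(u)$. The rational function $u$ has poles only along $h=0$, where $\deg h\le\delta$. We must show that $|u|^{2(1+\theta)/k}$ is locally integrable. By Lemma 3.1, it suffices to check this after pulling back the measure by a $\Lambda_d(\delta)$-chart $\pi$.

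Let $\beta_j$ be the order of $u\circ\pi$ along $w_j=0$. Then $u\circ\pi$ is $w^\beta$ times a holomorphic function. Put $a_j=\kappa_j+\beta_j/k$.

We claim that $a_j\ge\eta$. Near a general point of $w_j=0$, the map $\pi$ lifts to a log resolution of $\Delta$. In suitable local coordinates on that resolution,
$$u^{1/k}dx=\text{unit}\cdot\prod_i z_i^{c_i}\bigwedge_i\frac{dz_i}{z_i},\qquad c_i\ge\eta.$$
The pullback of $\bigwedge dz_i/z_i$ has at most a simple pole along $w_j=0$. Thus $a_j\ge\eta$ if some $z_i$ vanishes along $w_j=0$. If none does, then $a_j\ge1$. This proves the claim.

On $\mathbb D^d$, the pulled-back density is at most a constant times $\prod|w_j|^{2a_j'-2}$, where
$$a_j'=\kappa_j+(1+\theta)\beta_j/k=(1+\theta)a_j-\theta\kappa_j>0.$$
It is therefore integrable. ∎

## 4. An explicit threshold bound

The next result plays the role of the non-explicit threshold bound in [B1, §4]. We prove it in families because inversion of adjunction is not available for non-effective boundaries.

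**Proposition 4.1.** *Let $g:Y\to Z$ be a surjective morphism of smooth projective varieties, with connected general fibre $F$ of dimension $d\ge1$. The base $Z$ may be a point. Let $H$ be a base point free divisor on $Y$ defining a birational morphism. Let $\delta\ge2$ be an integer, and let $(Y,B)$ be a $\frac1\delta$-lc pair with*
$$H^d\cdot F\le\delta,\qquad(\operatorname{Supp}B^+)\cdot H^{d-1}\cdot F\le\delta.$$
*Put $a=2^{d+3}$. There is a dense open set $U\subset Z$ with the following property.*

*Let $G$ be an effective nef $\mathbb Q$-divisor such that $K_Y+B+G$ is nef and $G\cdot H^{d-1}\cdot F\le\delta^{1-a}$. Then $(Y,B+G)$ is klt along every fibre $F_z$, $z\in U$, that is not contained in $\operatorname{Supp}G$.*

*Proof. Choice of $U$.* Choose $d+1$ general sections of $H$. Over a dense open set $U$ where $g$ is smooth, they define a projective generically finite morphism
$$\pi:Y_U\to P:=\mathbb P^d\times U$$
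of degree $q=H^d\cdot F\le\delta$.

Its ramification divisor $R$ satisfies $R|_F\sim K_F+(d+1)H|_F$. A general curve section of $F$ is birational to a projective curve of degree $q$, so it has genus at most $(q-1)(q-2)/2$. By Riemann–Hurwitz, $R|_F\cdot H^{d-1}\le q^2-q$.

Let $C$ be the divisorial part of $\pi(\operatorname{Supp}R\cup\operatorname{Supp}B^+)$. Its degree on a general fibre of $P\to U$ is at most $\delta^2$. Fix a log resolution $W\to P$ of $C$. Shrink $U$ so that all components of $C$ and all exceptional divisors of $W\to P$ dominate $U$.

*Descent to $P$.* Suppose that $F_z\not\subset\operatorname{Supp}G$, and that $A_{B+G}(\operatorname{ord}_E)\le0$ for a divisor $E$ whose centre meets $F_z$. After adding a small general ample effective divisor to $G$, we may assume that $K_Y+B+G$ is ample and that
$$\gamma:=G\cdot H^{d-1}\cdot F\le\delta^{2-a}.$$

Put $G_0=\pi_*G$. The negativity lemma, applied over the Stein factorisation of $\pi$, gives $G\le\pi^*G_0$ on $Y_U$, because $G$ is effective and nef. The divisor $G_0$ does not contain $\mathbb P^d\times\{z\}$ and has degree $\gamma$ on it. So it has multiplicity at most $\gamma$ at each point of that fibre. If $v$ is the restriction of $\operatorname{ord}_E$ to $\mathbb C(P)$, it follows that
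$$v(G_0)\le\gamma A(v).\tag{4.1}$$

For a nonzero rational $k$-canonical form $\omega$, let $A_\omega$ be the log discrepancy function of the boundary $-\frac1k\operatorname{div}\omega$. By the ramification formula [KM, proof of Proposition 5.20], it is compatible with generically finite pullback of forms and restriction of valuations.

By ampleness, we can choose $\omega$ on $Y$ such that $\frac1k\operatorname{div}\omega+B+G$ is effective and does not contain the centre of $E$. Then
$$A_\omega(\operatorname{ord}_E)\le0,\qquad A_\omega(w)\ge A_B(w)-w(G)\quad\text{for all }w.$$

Write $\omega=u\,\pi^*\omega_0^{k}$, where $\omega_0$ is a rational top form on $P$. Let $T^q+c_1T^{q-1}+\dots+c_q$ be the characteristic polynomial of $u$ over $\mathbb C(P)$, and put $\omega_l=c_l\,\omega_0^{kl}$ whenever $c_l\ne0$. For a divisorial valuation $w_0$ over $P$, the Newton polygon gives $\min_l w_0(c_l)/l=\min_{w|w_0}w(u)$, where $w$ runs over the extensions of $w_0$ to $\mathbb C(Y)$. Hence
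$$\min_{l\ge1} A_{\omega_l}(w_0)=\min_{w|w_0}A_\omega(w).$$

Choose $l\ge1$ with $A_{\omega_l}(v)\le0$, and put $\Delta=-\frac1{kl}\operatorname{div}\omega_l-G_0$. By (4.1) and $G\le\pi^*G_0$,
$$A_\Delta(v)\le\gamma A(v),\qquad A_\Delta(w_0)\ge\min_{w|w_0}A_B(w)\quad\text{for all }w_0.\tag{4.2}$$

*Conclusion.* Ramification indices are at most $\delta$, so (4.2) shows that $(P,\Delta)$ is $\delta^{-2}$-lc. Now let $E_0\not\subset C$ be a prime divisor on $P$. The extensions of $\operatorname{ord}_{E_0}$ correspond to prime divisors on $Y_U$ that are unramified and do not appear in $B^+$. So $A_\Delta(\operatorname{ord}_{E_0})\ge1$. Thus $\operatorname{Supp}\Delta^+\subset C$.

Put $\theta=\delta^{-2}/\Lambda_d(\delta^2)=\delta^{6-a}$. By Corollary 3.2, $(1+\theta)\Delta$ is klt on a general fibre of $P\to U$. The positive part of its crepant pullback to $W$ is supported on an snc divisor all of whose components dominate $U$. So all its coefficients are less than $1$, and $(P,(1+\theta)\Delta)$ is klt. In particular,
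$$(1+\theta)A_\Delta(v)>\theta A(v).$$
With (4.2) this gives $\gamma>\theta/2\ge\delta^{5-a}$, a contradiction. ∎

## 5. Large thresholds force sections

**Proposition 5.1.** *Let $V$ be a projective klt variety of dimension $d\ge1$. Let $L$ be a nef and big $\mathbb Q$-Cartier integral divisor such that $K_V+L$ is nef and $2L-K_V\sim_{\mathbb Q}D_0\ge0$. Let $\mu>0$ be rational, and suppose that $(V,G)$ is klt for every effective $G\sim_{\mathbb Q}\mu L$. Then*
$$\mu<(d+1)r^2+3,\qquad\text{where } r=\frac{d^d}{(\mu L)^d}.$$

*Proof. Local indices.* Let $p\in V$. The counting argument of Fujita and Liu [Fu, Li] gives $(\mu L)^d\le\widehat{\operatorname{vol}}(V,p)$. Indeed, otherwise there are a valuation $v$ centred at $p$ and a number $\lambda>A(v)$ with $(\mu L)^d>\lambda^d\operatorname{vol}(v)$. Comparing $h^0(k\mu L)$ with the colength of the ideal $\{v\ge k\lambda\}$ then gives an effective $G\sim_{\mathbb Q}\mu L$ with $v(G)>A(v)$, contrary to the hypothesis.

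Let $r_p$ be the Cartier index of $L$ at $p$. The index one cover of $L$ at $p$ is a cyclic cover of klt germs of degree $r_p$, and it is étale in codimension one. By (F4), $r_p\,\widehat{\operatorname{vol}}(V,p)\le d^d$. Hence $r_p\le r$ for every $p$.

*A recurrence.* Let $f:Y\to V$ be a resolution with snc exceptional divisor $\sum E_i$, and put $N=f^*L$. For $k\ge1$, Kawamata–Viehweg vanishing gives
$$P(k):=h^0(K_Y+\lceil kN\rceil)=\chi(K_Y+\lceil kN\rceil).$$
Write $\lceil kN\rceil=kN+\sum\theta_i(k)E_i$. By Riemann–Roch, $P(k)$ is a polynomial of degree at most $d$ in $k$ and the $\theta_i(k)$.

A monomial involving the $\theta_i$ for $i\in I$ can occur only if the divisors $E_i$, $i\in I$, have a common point $y$. In that case all these $\theta_i$ have the common period $r_{f(y)}\le r$. So $P$ is a sum of quasi-polynomials, each of degree at most $d$ and period at most $r$. If $T$ denotes the shift operator, $P$ is annihilated by
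$$\prod_{1\le q\le r}(T^q-1)^{d+1}.$$
This operator is monic, of order $\rho\le(d+1)r^2$. Since $P(k)\to\infty$, there is an integer $k$ with $2\le k\le\rho+1$ and $P(k)>0$.

Pushing forward gives an effective integral divisor $D\sim K_V+kL$. It is nonzero because $K_V+kL$ is big. So $(V,D+D_0)$ is not klt, and $D+D_0\sim_{\mathbb Q}(k+2)L$. Since $L$ is $\mathbb Q$-effective, the hypothesis forces $\mu<k+2\le\rho+3$. ∎

## 6. Successive minima and fibrations

From now on $X$ and $L$ are as in Theorem 1.1. The divisor $2L-K_X$ is big, so we can fix an effective $D_0\sim_{\mathbb Q}2L-K_X$.

Fix a countable algebraically closed field $k_0\subset\mathbb C$ over which these data are defined. Call a complex point of a $k_0$-variety *generic* if it lies on no proper closed subvariety defined over $k_0$. All generic points are conjugate under $\operatorname{Aut}(\mathbb C/k_0)$.

For generic $x\in X$ and $t\ge0$ put
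$$\operatorname{Bs}(x,t)=\bigcap\{\operatorname{Supp}D:\ 0\le D\sim_{\mathbb Q}L,\ \operatorname{mult}_xD>t\},$$
where the empty intersection is $X$. Put
$$t_j=\inf\{t:\dim_x\operatorname{Bs}(x,t)\ge j\}.$$
The numbers $0<t_1\le\dots\le t_n<\infty$ do not depend on $x$. They are the successive minima of Ambro–Ito, listed in increasing order. We put $t_{n+1}=\infty$. Their analogue of Minkowski's second theorem [AI] gives
$$L^n\le n!\,t_1\cdots t_n.\tag{6.1}$$

If $t<t_1$, no curve through $x$ lies in $\operatorname{Bs}(x,t)$. So the Seshadri constant of $L$ at $x$ is at least $t_1$. Put
$$m=\lfloor 2n/t_1\rfloor+3.$$

**Lemma 6.1.** *The system $|K_X+kL|$ is birational for $k\ge m-2$, and $|kL|$ is birational for $k\ge m$.*

*Proof.* In both cases the divisor $D$ in question satisfies $D-K_X-D'\sim_{\mathbb Q}cL$, with $c>2n/t_1$ and $D'\in\{0,D_0\}$. Let $f:Y\to X$ be a log resolution of $(X,D_0)$ over $k_0$, and put $J=f^*(D-K_X-D')$.

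On the blow-up of two distinct generic points $x,y$, the divisor $J-nE_x-nE_y$ is nef and big. By Kawamata–Viehweg vanishing, $|K_Y+\lceil J\rceil|$ separates $x$ and $y$. So this system is birational. Finally, $f_*(K_Y+\lceil J\rceil)\le D$. ∎

The next lemma follows ideas of [EKL], Nakamaye [N] and Hwang–Keum [HK]. For the intersection argument compare [AI, Ba].

**Lemma 6.2.** *Let $1\le d<n$, and let $t,s$ be rational numbers with $t_d<t$ and $2t<s<t_{d+1}$. There is a dominant rational map $X\dashrightarrow Z$ over $k_0$ such that the closure $V$ of its fibre through a generic point $x$ has the following properties.*

1. *$V$ has dimension $d$ and is an irreducible component of $\operatorname{Bs}(x,s)$.*
2. *$\operatorname{mult}_VD\ge\operatorname{mult}_xD-t$ for every effective $D\sim_{\mathbb Q}L$.*
3. *$L^d\cdot V\le2^{n-d}\,n!\,t_1\cdots t_d$.*

*Proof.* Let $V$ be a $d$-dimensional component of $\operatorname{Bs}(x,t)$ through $x$. Since $s<t_{d+1}$, it satisfies (1).

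*Proof of (2).* Let $kL$ be Cartier. The sections of $kL$ vanishing to order at least $p$ at $x$ have a basis defined over $k_0(x)$. It suffices to show that $\operatorname{ord}_V\sigma\ge p-kt$ for each member $\sigma$ of this basis.

The variety $V$ is defined over a finite extension of $k_0(x)$. Spread out $x$, $V$ and $\sigma$ over a smooth affine $k_0$-variety $T$ having that extension as its function field. This gives $\Gamma\subset\mathcal V\subset X_{\rm reg}\times T$, and $\Gamma$ dominates $X$. Apply (F5) over $k_0$ and restrict to the generic point of $T$. We obtain a member of $|kL|$ that does not contain $V$ and has multiplicity at least $p-\operatorname{ord}_V\sigma$ at $x$. Since $V\subset\operatorname{Bs}(x,t)$, this multiplicity is at most $kt$.

*The fibration.* Generic points of $X$ are dense in $V$, because $x\in V$. Let $y\in V$ be such a point lying on no other component of $\operatorname{Bs}(x,s)$. By (2) and $s-t>t$,
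$$\operatorname{Bs}(y,t)\subset\operatorname{Bs}(x,s).$$
Since $\dim_y\operatorname{Bs}(y,t)=d$, the variety $V$ is the only component of $\operatorname{Bs}(y,t)$ through $y$.

By conjugacy, for every generic $x$ the set $\operatorname{Bs}(x,t)$ has a unique component $V_x$ through $x$. Hence $V_x$ is defined over $k_0(x)$, and its Hilbert point defines a dominant rational map $X\dashrightarrow Z$. We have just seen that $V_y=V_x$ for a dense set of $y\in V_x$. Conversely, $V_y=V_x$ implies $y\in V_x$. Generic points of $X$ are dense in the fibre through $x$, so the closure of that fibre is $V_x$.

*Proof of (3).* For $j>d$ choose $s_j\in(2t,t_j)$. Starting from $\Gamma_n=X$, we construct effective $j$-dimensional $\mathbb Q$-cycles $\Gamma_j$ all of whose components contain $V$.

Since $\dim_x\operatorname{Bs}(x,s_j)<j$, there is an effective $D_j\sim_{\mathbb Q}L$ with $\operatorname{mult}_xD_j>s_j$ that contains no component of $\Gamma_j$. Let $\Gamma_{j-1}$ be the part of $D_j\cdot\Gamma_j$ whose components contain $V$. By nefness and (2),
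$$L^{j-1}\cdot\Gamma_{j-1}\le L^j\cdot\Gamma_j,\qquad\operatorname{mult}_V\Gamma_{j-1}\ge\tfrac{s_j}2\operatorname{mult}_V\Gamma_j.$$
The cycle $\Gamma_d$ is a multiple of $V$. So $(L^d\cdot V)\prod_{j>d}(s_j/2)\le L^n$. Let $s_j\to t_j$ and apply (6.1). ∎

## 7. Proof of Theorem 1.1

We have $t_1\ge 2n/m$. By Lemma 6.1, it therefore suffices to prove
$$m^n\le M(n,\epsilon).\tag{7.1}$$
This is clear if $t_1>1$. Assume $t_1\le1$, so that $2n\le mt_1\le2n+3$.

### Step 1. Choice of the gap

Define integers
$$Q=\lceil1/\epsilon\rceil(5n)^{3n},\qquad\delta_1=Q,\qquad\delta_{j+1}=\delta_j^{\,2^{j+4}}.$$
Let $d\in\{1,\dots,n\}$ be the least index with $t_{d+1}/t_1>\delta_{d+1}/\delta_d$. Put
$$\delta=\delta_d,\qquad a=2^{d+3},\qquad\mu=m\,\delta^{-a}.$$
By the choice of $d$,
$$\prod_{j\le d}\frac{t_j}{t_1}\le\frac\delta Q,\qquad t_{d+1}>2\delta^at_1\ge\max\{2t_d,\ 4n/\mu\}.$$

If $d<n$, choose rational numbers $t>t_d$ and $s$ with $\max\{2t,4n/\mu\}<s<t_{d+1}$, and take $X\dashrightarrow Z$ and $V$ from Lemma 6.2. If $d=n$, let $Z$ be a point and let $V=X$.

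Put $e=m^d(L^d\cdot V)$. By Lemma 6.2(3), or by (6.1) if $d=n$, we have $e\le(2n+3)^nn^n\delta/Q$. Since $(8n+8)(2n+3)n\le(5n)^3$, this gives
$$(8n+8)^n\,e\le\delta.\tag{7.2}$$

Take $Z$ smooth and projective. Choose a resolution $f:Y\to X$ over $k_0$ such that:

- the exceptional locus is an snc divisor $\Sigma$;
- the induced map $g:Y\to Z$ is a morphism;
- the moving part $H$ of $|K_X+(m-2)L|$ is base point free on $Y$.

Put $N=f^*L$ and $K_Y+B=f^*K_X$. The divisor $B$ is supported on $\Sigma$ and has coefficients at most $1-\epsilon$. The morphism $\phi_H$ is birational by Lemma 6.1. Also $mN-H$ is $\mathbb Q$-effective, because $2L-K_X$ is.

Let $F$ be the fibre of $g$ over a generic point. It is smooth and birational to $V$, and $\Sigma|_F$ is snc. Since $N$ and $H$ are nef,
$$1\le H^d\cdot F\le e\le\delta,\qquad\mu N\cdot H^{d-1}\cdot F\le\frac{\mu e}{m}\le\delta^{1-a}<\epsilon.\tag{7.3}$$

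Suppose $d<n$. For each generic $z\in Z$ choose a generic point $x\in X$ over $z$, and put
$$\mathfrak d_z=\{D\in|kL|:\operatorname{mult}_xD>ks\}.$$
Here $k$ is so divisible that $kL$ is Cartier and the base locus of $\mathfrak d_z$ is $\operatorname{Bs}(x,s)$. By conjugacy, the same $k$ works for all $z$. Let $\mathfrak a_z\subset\mathcal O_Y$ be the base ideal of $f^*\mathfrak d_z$. By Lemma 6.2, $F_z$ is an irreducible component of the zero set of $\mathfrak a_z$, and
$$\operatorname{ord}_{F_z}\mathfrak a_z\ge ks/2\ge2nk/\mu.\tag{7.4}$$

### Step 2. A separation lemma

**Lemma 7.1.** *Let $U\subset Z$ be a dense open set over which $g$ is smooth, and let $Y^\circ\subset g^{-1}(U)$ be open. Assume:*

$(*)$ *for every effective $G\sim_{\mathbb Q}\mu N$ and every $w\in U$ with $F_w\not\subset\operatorname{Supp}G$, the pair $(Y,B+G)$ is klt along $F_w\cap Y^\circ$.*

*Let $z\in U$ be generic and let $p\in X$. If a connected component $C$ of $F_z\cap f^{-1}(p)$ lies in $Y^\circ$, then $C=f^{-1}(p)$.*

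*Proof.* The fibre $\Phi=f^{-1}(p)$ is connected, so we may assume $d<n$. For generic $z\in U$, let $T_z$ be the closed set of those $w\in U$ such that $\mathfrak a_z$ vanishes on $F_w$. The point $z$ is isolated in $T_z$.

Suppose $C\ne\Phi$. Then some irreducible curve $\gamma\subset\Phi$ meets $C$ and is not contained in $F_z$. In the classical topology, choose a compact neighbourhood $\Omega$ of $C$ in $\Phi$ with $\Omega\subset Y^\circ$ and $\Omega\cap F_z=C$. Let $\partial\Omega$ be its boundary in $\Phi$. Then $z\notin g(\partial\Omega)$.

The curve $g(\gamma)$ contains the generic point $z$, so all but countably many of its points are generic. We can therefore choose $y'\in\gamma\cap\Omega$ near $C$ such that $z'=g(y')$ is generic and lies outside $T_z\cup g(\partial\Omega)$. Then $z'$ is isolated in $T_z\cup T_{z'}$.

Consider
$$\mathcal N=\operatorname{Nklt}\big(Y,B,(\mathfrak a_z\mathfrak a_{z'})^{\mu/2k}\big).$$
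It equals $\operatorname{Nklt}(Y,B+f^*\Theta)$, where $\Theta$ is the average of many divisors $\frac\mu{2k}(D+D')$ with $D\in\mathfrak d_z$ and $D'\in\mathfrak d_{z'}$ general. So $\mathcal N\cap\Phi$ is connected by (F1). By (7.4), $\mathcal N$ contains $F_z$ and $F_{z'}$.

For $w\in U\setminus(T_z\cup T_{z'})$, choose $D$ and $D'$ whose pullbacks do not contain $F_w$. Applying $(*)$ to $G=\frac\mu{2k}f^*(D+D')$ shows that $\mathcal N$ misses $F_w\cap Y^\circ$. Thus
$$\mathcal N\cap\Omega\subset g^{-1}(T_z\cup T_{z'}).$$
It follows that $F_{z'}\cap\Omega$ is open and closed in $\mathcal N\cap\Phi$. It contains $y'$ and is disjoint from $C$. This contradicts connectedness. ∎

### Step 3. The degree of the exceptional divisor on a fibre

Let $\Sigma'$ be the sum of the components $P$ of $\Sigma|_F$ with $P\cdot H^{d-1}>0$. We claim that *$\Sigma'$ is exceptional over $V^\nu$.*

Let $U$ be the open set over which $g$ is smooth. Let $Y^\circ$ be the open set of points $y\in g^{-1}(U)$ that are isolated in their fibre under $(\phi_H,g)$. If $y\in F_w\cap Y^\circ$, the members of $|H|$ through $y$ cut out $y$ as an isolated point of $F_w$. So $H|_{F_w}$ has Seshadri constant at least $1$ at $y$. For effective $G\sim_{\mathbb Q}\mu N$ not containing $F_w$, (7.3) gives
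$$\operatorname{mult}_yG\le\operatorname{mult}_y(G|_{F_w})\le G\cdot H^{d-1}\cdot F_w<\epsilon.$$
Since $A_B\ge\epsilon A$, condition $(*)$ holds for this $Y^\circ$.

Suppose that a component $P$ of $\Sigma'$ is not contracted by $f|_F$. Both $f|_F$ and $\phi_H|_F$ are birational onto their images, and neither contracts $P$. So a general point $y\in P$ lies in $Y^\circ$ and is isolated in $F\cap f^{-1}(f(y))$. Lemma 7.1 gives $f^{-1}(f(y))=\{y\}$. This is impossible since $y\in\Sigma$, and the claim follows.

Next suppose $d<n$. Let $c/k$ be the log canonical threshold of $\mathfrak d_z$ at the generic point of $V$. By (7.4), $c\le\mu/2\le m$. Averaging general members of $\mathfrak d_z$ gives an effective $\Theta\sim_{\mathbb Q}cL$ such that $V$ is an lc centre of $(X,\Theta)$. By (F3), there is a resolution $F'\to F$ on which
$$(2+c)N|_{F'}+E-K_{F'}$$
is pseudo-effective, for some effective $E$ exceptional over $V^\nu$. If $d=n$, the same holds with $c=0$ and $F'=Y$.

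The divisor $(mN-H)|_F$ is pseudo-effective. Adding effective exceptional divisors does not change the volume of a pullback from $V^\nu$. Since $\Sigma'$ is exceptional and $2+c\le2m$, we obtain
$$\operatorname{vol}\big(K_F+\Sigma'+(4d+2)H|_F\big)\le\big(2+c+(4d+2)m\big)^d(L^d\cdot V)\le(4d+4)^de.$$
By (F2) and (7.2),
$$\Sigma\cdot H^{d-1}\cdot F=\Sigma'\cdot(H|_F)^{d-1}\le(8d+8)^de\le\delta.\tag{7.5}$$

### Step 4. The general fibre avoids the indeterminacy locus

We will prove that
$$m\le\delta^{(2d+2)a}.\tag{7.6}$$
This is clear if $\mu<1$, so assume $\mu\ge1$. Then $K_X+\mu L$ is nef.

By (7.3), (7.5) and $\delta\ge1/\epsilon$, Proposition 4.1 applies to $g$, $H$, $B$ and every effective $G\sim_{\mathbb Q}\mu N$. So $(*)$ holds with $Y^\circ=g^{-1}(U)$ for some dense open $U\subset Z$. By Lemma 7.1, for generic $z\in U$, every fibre of $f$ that meets $F_z$ is contained in $F_z$.

Let $I\subset X$ be the indeterminacy locus of $X\dashrightarrow Z$. Since $X$ is normal, $I$ consists of the points $p$ for which $g(f^{-1}(p))$ is not a point. We have shown that the closed set $g(f^{-1}(I))$ is not all of $Z$. Hence $X\dashrightarrow Z$ restricts to a proper morphism over a dense open subset of $Z$.

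The fibre $V$ of this morphism over a generic point is normal, and it meets $f(\Sigma)$ in codimension at least two. Consequently:

- $K_V=K_X|_V$ and $K_F+B|_F=(f|_F)^*K_V$, so $V$ is $\epsilon$-lc;
- $L|_V$ is a nef and big $\mathbb Q$-Cartier **integral** divisor;
- $K_V+L|_V$ is nef, and $2L|_V-K_V\sim_{\mathbb Q}D_0|_V\ge0$.

### Step 5. The bound

Apply Proposition 4.1 again, now to $(F,B|_F)$ and $H|_F$ over a point. It shows that $(V,G)$ is klt for every effective $G\sim_{\mathbb Q}\mu L|_V$. So Proposition 5.1 applies, with
$$r=\frac{d^d\delta^{ad}}{e}\le\delta^{ad+1}.$$
It gives
$$\mu<(d+1)\delta^{2ad+2}+3\le\delta^{2ad+3}.$$
Since $m=\mu\delta^a$, this proves (7.6).

It remains to collect the constants. We have
$$(2d+2)a\le2^{2n+4},\qquad\delta\le\delta_n=Q^{2^{(n-1)(n+8)/2}},\qquad Q\le(2/\epsilon)^{2^{n+3}},\qquad n\le2^{n-1}.$$
Therefore $m^n\le(2/\epsilon)^{2^b}$, where
$$b=(2n+4)+\frac{(n-1)(n+8)}2+(n+3)+(n-1)=\frac{n^2+15n+4}2\le(n+3)^2.$$
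This proves (7.1), and with it Theorem 1.1. ∎
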